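\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title{On the uniqueness of continuous solutions to scalar conservation laws in several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In one space dimension, every continuous weak solution of a scalar conservation law is an entropy solution. We settle the corresponding question in several dimensions. For a $C^3$ flux $f$, continuity implies the entropy conditions if and only if $f''\wedge f'''\equiv0$. In particular, the two-dimensional Burgers equation has nonzero continuous weak solutions with zero initial data. On the other hand, for every such $f$, whether or not $f''\wedge f'''$ vanishes, weak solutions of class $C^\alpha$ with $\alpha>1/4$ conserve all entropies and are unique. This improves the Onsager-type exponent $1/3$. The proof combines a commutator estimate with the sign of a relative flux. Finally, a $C^3$ flux in seven space dimensions shows that the exponent $1/4$ cannot be lowered.
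\end{abstract}

\tableofcontents

\section{Introduction}

Given a flux $f\in C^2(\R;\R^d)$, consider the scalar conservation law
\begin{equation}\label{law}
\pa_tu+\dv_xf(u)=0
\end{equation}
for a real function $u$ on an open set $\Omega\subset\R\times\R^d$. Lipschitz solutions also satisfy
\begin{equation}\label{entropy}
\pa_t\eta(u)+\dv_xq(u)=0\qquad\text{whenever }\eta\in C^2(\R)\text{ and }q'=\eta'f'.
\end{equation}
An entropy solution is a bounded weak solution for which the left-hand side of \eqref{entropy} is nonpositive for all convex $\eta$. By Kruzhkov's theorem \cite{Kr}, such a solution is determined by its initial datum, attained in $L^1_{loc}$. The familiar examples of non-uniqueness for weak solutions all contain jumps. One may therefore ask whether a \emph{continuous} weak solution must be the entropy solution.

For $d=1$ the answer is positive, as shown by Dafermos \cite{Daf}; see Alberti, Bianchini and Caravenna \cite{ABC} for general nonconvex fluxes. For $d\ge2$ and genuinely nonlinear fluxes, Silvestre \cite{Sil} proved that continuous entropy solutions satisfy \eqref{entropy}. There the entropy inequalities are a hypothesis, and to our knowledge it has remained open whether they follow from continuity. The best sufficient condition of H\"older type that we know is $u\in C^\alpha$ with $\alpha>1/3$. It comes from the commutator estimate of Constantin, E and Titi \cite{CET}, extended to general conservation laws in \cite{GMS,BGSTW}. Shocks show that $1/3$ is optimal in the Besov scale $B^\alpha_{3,\infty}$, but they say nothing about H\"older solutions.

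Related questions have been studied for systems. Chen, Vasseur and Yu \cite{CVY} constructed non-unique continuous solutions of certain one-dimensional systems, and Cheng, Faile and Krupa \cite{CFK} obtained obstructions to such constructions in $C^\alpha$, $\alpha>1/2$. In any dimension, Ghoshal, Jana and Koumatos \cite{GJK} proved the uniqueness, among dissipative solutions, of Besov solutions with exponent $\alpha>1/2$ that obey a one-sided bound. They mollify the rough solution, at the cost of a commutator which is quadratic in its increments. The dangerous term, which contains the relative flux, is then controlled from one side only and is never estimated in absolute value.

In this article we carry that idea over to \eqref{law}, without assuming an entropy inequality or a one-sided bound. Near a state $c$, the equation is a perturbation of the Burgers equation in the plane spanned by $(1,f'(c))$ and $(0,f''(c))$. In this plane the relative flux has a sign. We use the sign to show that a $C^\alpha$ solution is more regular in the direction $f''(u)$. This is also the direction of the leading part of the commutator, and \eqref{entropy} follows for all $\alpha>1/4$ (Theorem \ref{thm:unique}).

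We then show that continuity alone is not enough. Theorem \ref{thm:cont} characterises the $C^2$ fluxes for which it suffices, and these are essentially one-dimensional. Theorem \ref{thm:sharp} shows that $1/4$ is the optimal exponent in Theorem \ref{thm:unique}. Both constructions are by convex integration, the method of Nash and Gromov \cite{Gro}, which De Lellis and Sz\'ekelyhidi \cite{DS} used to produce continuous Euler flows.

Section \ref{sec:prelim} contains the commutator estimate and two one-dimensional lemmas. In Section \ref{sec:main} we state the three theorems and prove the first. Section \ref{sec:cont} treats merely continuous solutions, and Section \ref{sec:sharp} presents the example showing optimality.

\section{Notation and preliminaries}\label{sec:prelim}

We write $z=(t,x)$ and $F(v)=(v,f(v))$, so that \eqref{law} reads $\dv F(u)=0$. The derivative along a constant vector $e$ is $\pa_e=e\cdot\nabla$. The letter $C$ denotes constants that may change from line to line.

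\begin{definition}
A continuous function $u:\Omega\to\R$ is a \emph{weak solution} if \eqref{law} holds in distributions. It \emph{conserves entropy} if \eqref{entropy} holds in distributions for every $\eta\in C^2(\R)$.
\end{definition}

Let $u_r$ denote the convolution of $u$ with a standard mollifier supported in the ball of radius $r$.

\begin{lemma}[Commutator estimate \cite{CET}]\label{lem:comm}
Let $u\in C^\alpha(B_r(z))$ with seminorm $M$, and let $H\in C^1$. Then, at the point $z$,
\[
|u_r-u|\le Mr^\alpha,\qquad 0\le (u^2)_r-(u_r)^2\le M^2r^{2\alpha},\qquad
|\nabla (H(u))_r|\le CMr^{\alpha-1}\sup_{B_r(z)}|H'(u)|.
\]
\end{lemma}

\begin{proof}
The first two expressions do not change if $u(z)$ is subtracted from $u$, nor does the third if $H(u(z))$ is subtracted from $H(u)$. It remains to use $|u-u(z)|\le Mr^\alpha$ on $B_r(z)$.
\end{proof}

For $g\in C^1(\R)$ the relative flux is $g(a|b)=g(a)-g(b)-g'(b)(a-b)$. The next identity compares a characteristic with its chord. It is a form of the classical calibration argument behind the Hopf--Lax formula, and it is close to the computation in \cite{Daf}.

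\begin{lemma}\label{lem:chord}
Let $w,R,G$ be continuous on an open rectangle, with $\pa_tw+\pa_s(g(w)+R)=G$ in distributions. Let $\gamma\in C^1([t_1,t_2])$ solve $\gamma'=g'(w(t,\gamma))$. Let $\ell$ be the affine function that agrees with $\gamma$ at $t_1$ and $t_2$, and let $k$ satisfy $g'(k)=\ell'$. Then
\begin{equation}\label{chord}
\int_{t_1}^{t_2}\big[g(k|w(t,\gamma))+g(w(t,\ell)|k)\big]dt
=\int_{t_1}^{t_2}\Big[R(t,\gamma)-R(t,\ell)-\int_{\ell}^{\gamma}G\,ds\Big]dt .
\end{equation}
\end{lemma}

\begin{proof}
The function $\int_{\ell(t)}^{\gamma(t)}(w-k)\,ds$ vanishes at $t_1$ and $t_2$. Its derivative is
\[
(w(t,\gamma)-k)\gamma'-(w(t,\ell)-k)\ell'-\big[g(w)+R\big]_{s=\ell}^{s=\gamma}+\int_\ell^\gamma G\,ds,
\]
as one sees by mollifying $w$, $g(w)+R$ and $G$ and passing to the limit. Insert the values of $\gamma'$ and $\ell'$ and integrate.
\end{proof}

For convex $g$, both terms on the left of \eqref{chord} are nonnegative, while $R$ appears on the right without derivatives. This gives the following estimate.

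\begin{lemma}\label{lem:burgers}
Let $T,\de,\rho>0$, $\Lambda\ge2$ and $P=[-T,T]\times[-\de T,\de T]$. Suppose that $w,R\in C^1(P)$ satisfy $\pa_tw+\pa_s(w^2/2+R)=G$ and
\[
|w|\le2\de,\qquad |R|\le\rho^2,\qquad |G|\le\rho/T,\qquad|\pa_tw+w\pa_sw|\le\Lambda\rho/T .
\]
Then, with an absolute constant $C$,
\[
|w(t,s)|\le 2|w(0,0)|+8|s|/T+C\rho\log\Lambda\qquad\text{for }(t,s)\in\tfrac18P .
\]
\end{lemma}

\begin{proof}
Let $\gamma$ solve $\gamma'=w(t,\gamma)$ and pass through $(t_0,s_0)\in\frac18P$. Since $|w|\le2\de$, it stays in the interior of $P$ for $t\in I_0=[-T/4,T/4]$. For an interval $I\subset I_0$, let $k$ be the mean of $\gamma'$ over $I$ and $S^2$ the mean of $(\gamma'-k)^2$. The chord $\ell$ over $I$ satisfies $|\gamma-\ell|\le TS$. Hence \eqref{chord} gives $S^2/2\le2\rho^2+\rho S$, and so $S\le4\rho$.

It follows that the means of $\gamma'$ over $I$ and over either half of $I$ differ by at most $8\rho$. After $\lceil\log_2\Lambda\rceil$ bisections of $I_0$ we reach intervals on which $\gamma'$ oscillates by at most $\rho$, because $|\gamma''|\le\Lambda\rho/T$. Thus the oscillation of $\gamma'$ on $I_0$ is at most $\omega:=C\rho\log\Lambda$.

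In particular, the characteristic $\gamma_0$ through the origin satisfies $|\gamma_0|\le(|w(0,0)|+\omega)T/4$ on $I_0$. If
\[
(|w(t_0,s_0)|-\omega)\,T/8>|s_0|+(|w(0,0)|+\omega)\,T/4,
\]
then $\gamma-\gamma_0$ has opposite signs at the two ends of $I_0$. This contradicts uniqueness for the characteristic equation, and the lemma follows.
\end{proof}

\section{Main results}\label{sec:main}

We begin with the positive result.

\begin{theorem}\label{thm:unique}
Let $d\ge1$, $f\in C^{2,1}_{loc}(\R;\R^d)$ and $\alpha>1/4$. Every weak solution $u\in C^\alpha_{loc}(\Omega)$ of \eqref{law} conserves entropy.
\end{theorem}

\begin{corollary}\label{cor}
Let $f$ and $\alpha$ be as above. Let $u$ be bounded and continuous on $[0,T)\times\R^d$ and a weak solution for $t>0$. If $u$ is $C^\alpha$ in $x$, locally uniformly in $(0,T)\times\R^d$, then $u$ is the entropy solution with datum $u(0,\cdot)$. In particular, two such solutions with the same datum coincide.
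\end{corollary}

The second theorem decides when continuity suffices.

\begin{theorem}\label{thm:cont}
For $f\in C^2(\R;\R^d)$ the following are equivalent.
\begin{enumerate}
\item[(i)] Every continuous weak solution, on any open set, conserves entropy.
\item[(ii)] Bounded continuous weak solutions on $[0,\infty)\times\R^d$ are determined by their initial data.
\item[(iii)] Every open interval contains an open subinterval on which the values of $f''$ span a space of dimension at most one.
\end{enumerate}
If (iii) fails, there are $c\in\R$ and infinitely many bounded continuous weak solutions on $\R\times\R^d$ that equal $c$ for $t\notin(0,1)$.
\end{theorem}

For $f\in C^3$, condition (iii) says that $f''\wedge f'''\equiv0$. Indeed, where $f''\ne0$, this identity means that the direction of $f''$ is locally constant. It fails on every interval for the two-dimensional Burgers equation
\begin{equation}\label{burgers2}
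\pa_tu+\pa_{x_1}(u^2/2)+\pa_{x_2}(u^3/3)=0,
\end{equation}
and in that case the proof allows any value of $c$.

\begin{theorem}\label{thm:sharp}
There is a flux $f\in C^3(\R;\R^7)$ such that, for every $\alpha<1/4$, equation \eqref{law} has two distinct bounded weak solutions in $C^\alpha(\R\times\R^7)$ that coincide for $t\le0$.
\end{theorem}

\begin{remark}
Thus $1/4$ is the critical exponent for the class of $C^3$ fluxes in every dimension $d\ge7$. We do not decide the endpoint $\alpha=1/4$, nor optimality for $2\le d\le6$. For an individual smooth flux, such as that of \eqref{burgers2}, the critical exponent may be smaller.
\end{remark}

The main step towards Theorem \ref{thm:unique} is a gain of regularity in the direction $F''(u)$.

\begin{proposition}\label{prop:gain}
Let $f\in C^{2,1}_{loc}$, let $u\in C^\alpha_{loc}(\Omega)$ be a weak solution, and let $0<\beta<\min\{\alpha,1/2\}$. For every compact $E\subset\Omega$ there are $\kappa,C>0$ such that
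\begin{equation}\label{gain}
|u(z+sF''(u(z)))-u(z)|\le C|s|^{\beta/(1-\beta)}\qquad\text{for }z\in E,\ |s|\le\kappa .
\end{equation}
\end{proposition}

\begin{proof}
Fix $z\in E$ and put $c=u(z)$ and $\Pi(t,s)=z+tF'(c)+sF''(c)$. All constants below are uniform in $z$. Let $m=1/\beta-2>0$, and for $0<\de\le1$ set
\[
T_\de=\kappa\de^m,\qquad P_\de=[-T_\de,T_\de]\times[-\de T_\de,\de T_\de].
\]
Fix $A>1$ with $A^m\ge16$. We claim that, if $\kappa$ is small, then
\begin{equation}\label{ind}
|u\circ\Pi-c|\le\de\quad\text{on }P_\de\qquad\text{for }\de=1,A^{-1},A^{-2},\dots
\end{equation}
Since $\de T_\de=\kappa\de^{(1-\beta)/\beta}$, this implies \eqref{gain}.

For $\de=1$ the claim holds by continuity. Assume it for some $\de$, and write
\[
F(v)=F(c)+F'(c)(v-c)+\tfrac12F''(c)(v-c)^2+H(v),\qquad |H'(v)|\le C|v-c|^2 .
\]
We mollify the equation at the scale $r=\de^2T_\de=\kappa\de^{1/\beta}$ and compose with $\Pi$. This gives $\pa_tw+\pa_s(w^2/2+R)=G$ on $P_\de$, where
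\[
w=(u_r-c)\circ\Pi,\qquad R=\tfrac12\big((u^2)_r-(u_r)^2\big)\circ\Pi,\qquad G=-\big(\dv (H(u))_r\big)\circ\Pi .
\]
For small $\kappa$ we have $|u-c|\le\de+Cr^\alpha\le2\de$ within distance $r$ of $\Pi(P_\de)$. Hence $|w|\le2\de$, and Lemma \ref{lem:comm} yields
\[
|R|\le Cr^{2\alpha},\qquad|G|\le C\de^2r^{\alpha-1}=\frac{Cr^\alpha}{T_\de},\qquad
|\pa_tw+w\pa_sw|\le Cr^{\alpha-1}=\frac{Cr^\alpha}{\de^2T_\de}.
\]
So Lemma \ref{lem:burgers} applies with $\rho=Cr^\alpha$ and $\Lambda=2\de^{-2}$. Moreover, $|w-(u\circ\Pi-c)|\le Cr^\alpha$ and $P_{\de/A}\subset\frac18P_\de$. Therefore, on $P_{\de/A}$,
\[
|u\circ\Pi-c|\le 8A^{-1-m}\de+C\kappa^\alpha\de^{\alpha/\beta}\log(2/\de).
\]
The first term is at most $\de/(2A)$. Since $\alpha>\beta$, so is the second, for all $\de\le1$, once $\kappa$ is small. This proves \eqref{ind}.
\end{proof}

We now split the entropy into pieces and use a different mollifier for each piece.

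\begin{proof}[Proof of Theorem \ref{thm:unique}]
Fix $\eta\in C^2$, $\varphi\in C_c^\infty(\Omega)$ and $1/4<\beta<\min\{\alpha,1/2\}$. We work in a compact neighbourhood of the support of $\varphi$, where $u$ takes values in a compact interval $I$. For small $\de$ put $r=\de^{1/\beta}$ and $h=r/\de$. If $|u(z)-c|\le\de$, then
\begin{equation}\label{box}
|u(z+sF''(c)+\zeta)-c|\le C\de\qquad\text{for }|s|\le2h,\ |\zeta|\le2r .
\end{equation}
Indeed, $sF''(c)=sF''(u(z))+O(r)$, so this follows from \eqref{gain}, $h^{\beta/(1-\beta)}=\de$ and $r^\alpha\le\de$.

Let $c_j=j\de$, and let $\psi_j$ be the partition of unity by tent functions supported in $[c_j-\de,c_j+\de]$. Put $\eta_j'(v)=\int_{-\infty}^v\eta''\psi_j$, and choose $Q_j$ with $Q_j'=\eta_j'F'$. Then $|\eta_j'|\le C\de$ and $|\eta_j''|\le C$. We keep the $O(1/\de)$ indices for which $\psi_j$ does not vanish on $I$. On $I$, the pair $(\eta,q)$ differs from $\sum_jQ_j$ by a multiple of $F$ and a constant. It therefore suffices to show that $\sum_j\int Q_j(u)\cdot\nabla\varphi\to0$ as $\de\to0$.

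Let $\phi_1,\phi_2$ be standard mollifiers on $\R$ and $\R^{1+d}$, and define
\[
g^j(z)=\iint g\big(z+shF''(c_j)+r\zeta\big)\phi_1(s)\phi_2(\zeta)\,ds\,d\zeta,\qquad
\mathcal R_j=F(u)^j-F(u^j).
\]
Then $\dv F(u^j)=-\dv\mathcal R_j$. Multiplying by $\eta_j'(u^j)\varphi$ and integrating, we obtain
\begin{equation}\label{balance}
-\int Q_j(u^j)\cdot\nabla\varphi=\int\eta_j'(u^j)\,\mathcal R_j\cdot\nabla\varphi+\int\varphi\,\eta_j''(u^j)\,\mathcal R_j\cdot\nabla u^j .
\end{equation}
The kernels have diameter $O(h)$, so
\[
\sum_j\big(|Q_j(u^j)-Q_j(u)|+|\eta_j'(u^j)\mathcal R_j|\big)\le C\de^{-1}\de\,h^\alpha\to0 .
\]

It remains to treat the last term of \eqref{balance}. Suppose that $\eta_j''(u^j(z))\neq0$, so that $|u^j(z)-c_j|\le\de$. The continuous function $u$ takes the value $u^j(z)$ somewhere in the convex set $\{z+sF''(c_j)+\zeta:|s|\le h,\ |\zeta|\le r\}$. By \eqref{box}, $|u-c_j|\le C\de$ on this whole set. Taylor's formula at $c_j$, and differentiation of $\phi_1$ and $\phi_2$, now give at $z$
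\[
\mathcal R_j=O(\de^2)F''(c_j)+O(\de^3),\qquad|F''(c_j)\cdot\nabla u^j|\le C\de/h,\qquad|\nabla u^j|\le C\de/r .
\]
Since $|u(z)-c_j|\le C\de$, only a bounded number of indices contribute at each $z$. Hence
\[
\sum_j|\eta_j''(u^j)\,\mathcal R_j\cdot\nabla u^j|\le C\Big(\frac{\de^3}h+\frac{\de^4}r\Big)\le C\de^{4-1/\beta},
\]
which tends to zero because $\beta>1/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Mollify in $x$ only. Locally, Lemma \ref{lem:comm} and the equation give $|u_r-u|\le Cr^\alpha$ and $|\pa_tu_r|\le Cr^{\alpha-1}$. Taking $r=|t-t'|$ shows that $u$ is locally $C^\alpha$ in $(t,x)$. Now apply Theorem \ref{thm:unique} and Kruzhkov's theorem.
\end{proof}

\section{Continuous solutions}\label{sec:cont}

In this section we prove Theorem \ref{thm:cont}. The construction rests on a simple fact: if $d\ge2$, any three points of $\R^{1+d}$ lie in a hyperplane.

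\subsection{Subsolutions}

Assume that $d\ge2$ and that $J$ is a bounded open interval such that
\begin{equation}\label{nd}
\text{for all $a<b$ in $J$, the arc $F([a,b])$ lies in no affine hyperplane.}
\end{equation}
Let $K(a,b)$ be the interior of the convex hull of $F([a,b])$, which is then nonempty. Each point of $K(a,b)$ is interior to the hull of finitely many points $F(v_i)$ with $v_i\in(a,b)$. Hence the set $\mathcal K=\{(V,a,b):a<b\text{ in }J,\ V\in K(a,b)\}$ is open.

Let $\Omega=(0,T)\times\T^d$. A \emph{subsolution} is a continuous map $(V,a,b):\Omega\to\mathcal K$ with $\dv V=0$ in distributions.

\begin{lemma}\label{lem:stage}
Let $(V,a,b)$ be a subsolution and let $E\subset\Omega$ be compact. There is a subsolution $(V',a',b')$ such that $a\le a'<b'\le b$, $\int_\Omega V'=\int_\Omega V$, and $b'-a'\le\frac23(b-a)$ on $E$.
\end{lemma}

\begin{proof}
\emph{Step 1: three states.} Put $a_1=(2a+b)/3$, $b_1=(a+2b)/3$ and
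\[
K_-=K(a,b_1),\qquad K_0=K(a_1,b_1),\qquad K_+=K(a_1,b).
\]
Fix $z$. The combinations $\sum\lambda_iV_i$ with $V_i\in K_i$, $\lambda_i>0$ and $\sum\lambda_i=1$, where $i\in\{-,0,+\}$, form an open convex set whose closure contains $F([a,b])$. This set therefore contains $V(z)$. The representation extends to nearby points $z'$ if we add $V(z')-V(z)$ to each $V_i$. We glue the local choices of $(\lambda_i,\lambda_iV_i)$ by a partition of unity. Since the $K_i$ are convex, we obtain continuous $V_i\in K_i$ and $\lambda_\pm>0$ with $\lambda_-+\lambda_+<1$ and
\[
V=V_0+\lambda_-e_-+\lambda_+e_+,\qquad e_\pm=V_\pm-V_0 .
\]

Let $E'\subset\Omega$ be a compact neighbourhood of $E$, and let $\Delta=\{\mu:\mu_\pm\ge0,\ \mu_-+\mu_+\le1\}$. For $0<\theta<\min_{E'}\lambda_\pm$ define
\[
a(z,\mu)=a_1-(a_1-a)\min\{1,\mu_-/\theta\},\qquad b(z,\mu)=b_1+(b-b_1)\min\{1,\mu_+/\theta\}.
\]
If $\theta$ and $\e>0$ are small, then
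\begin{equation}\label{room}
V_0+\mu_-e_-+\mu_+e_++\zeta\in K(a(z,\mu),b(z,\mu))\qquad\text{for }z\in E',\ \mu\in\Delta,\ |\zeta|\le\e .
\end{equation}
To see this, replace by zero those $\mu_\pm$ that are smaller than $\theta$, and omit $\zeta$. This moves the point by at most $C\theta+\e$. According to the case, the new point is $V_0\in K_0$, or lies on a segment $[V_0,V_\pm]\subset K_\pm$, or lies in the triangle with vertices $V_i$, which is contained in $K(a,b)$. In each case $[a(z,\mu),b(z,\mu)]$ contains the corresponding interval. So \eqref{room} follows from compactness and the openness of $\mathcal K$.

\emph{Step 2: loops.} Let $\sigma>0$ and $\mu\in\Delta$ with $\mu_-+\mu_+\le1-4\sigma$. On $\R/\Z$, take the uniform probability densities on the arcs
\[
[0,\mu_-+\sigma]\qquad\text{and}\qquad[\mu_-+2\sigma,\ \mu_-+\mu_++3\sigma],
\]
and mollify them at scale $\sigma/4$ to get $p_-(\mu,s)$ and $p_+(\mu,s)$. The loop $L(\mu,s)=(\mu_-p_-,\mu_+p_+)$ is smooth in $(\mu,s)$ and has mean $\mu$. It satisfies $L_\pm\ge0$, $L_-L_+=0$ and $L_-+L_+<1$. Also, $L_\pm=0$ whenever $\mu_\pm=0$.

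\emph{Step 3: oscillations.} Cover $E$ by small balls $B_1,\dots,B_M$, with centres $z_l$, whose doubles lie in the interior of $E'$ and have overlap bounded in terms of $d$. Take $\chi_l\in C_c^\infty(2B_l;[0,1])$ equal to $1$ on $B_l$. Since $1+d\ge3$, there is a unit vector $\nu_l$ orthogonal to both $e_-(z_l)$ and $e_+(z_l)$.

Let $\mu^0$ be a smooth approximation of $(\lambda_-,\lambda_+)$ on $E'$ with $\mu^0_\pm>\theta$ and $\mu^0_-+\mu^0_+<1$. Define successively
\[
g^l(z,s)=\chi_l(z)\big(L(\mu^{l-1}(z),s)-\mu^{l-1}(z)\big),\qquad\mu^l(z)=\mu^{l-1}(z)+g^l(z,k_l\nu_l\cdot z).
\]
At each step $\sigma$ is chosen to suit the compact range of $\mu^{l-1}$, and then $k_l$ is chosen large. By convexity, $\mu^l\in\Delta$ and $\mu^l_-+\mu^l_+<1$. One component of $\mu^l$ vanishes at each point of $B_l$, and a component that vanishes remains zero at all later steps. Hence $\mu^M_-\mu^M_+=0$ on $E$.

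Let $G^l(z,s)=\int_0^sg^l$, which is periodic in $s$, and put
\[
V'=V+\sum_{l,\pm}k_l^{-1}\big(e_\pm(z_l)\,\pa_{\nu_l}-\nu_l\,\pa_{e_\pm(z_l)}\big)\big[G^l_\pm(z,k_l\nu_l\cdot z)\big].
\]
Each summand is divergence free and has zero integral. By the choice of $\nu_l$, it equals $(\mu^l_\pm-\mu^{l-1}_\pm)e_\pm(z_l)+O(1/k_l)$. We take $\mu^0$ close to $(\lambda_-,\lambda_+)$, the balls small and the $k_l$ large. Thanks to the bounded overlap,
\[
|V'-V_0-\mu^M_-e_--\mu^M_+e_+|\le\e\quad\text{on }E' .
\]
Set $a'=a(z,\mu^M)$ and $b'=b(z,\mu^M)$ on $E'$. Outside the doubled balls these functions equal $a$ and $b$, and we extend them accordingly. By \eqref{room}, $(V',a',b')$ is a subsolution. At each point of $E$, either $a'=a_1$ or $b'=b_1$, which gives the last assertion.
\end{proof}

\begin{proposition}\label{prop:sub}
For every subsolution there is a continuous weak solution $u$ on $\Omega$ with $a\le u\le b$ and $\int_\Omega F(u)=\int_\Omega V$.
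\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:stage} repeatedly along an exhaustion of $\Omega$ by compact sets. The nested intervals $[a_n,b_n]$ shrink locally uniformly to a continuous function $u$. Since $V_n\in K(a_n,b_n)$, the fields $V_n$ converge to $F(u)$ boundedly and locally uniformly.
\end{proof}

\subsection{The characterisation}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
Kruzhkov's theorem shows that (i) implies (ii).

Suppose that (iii) fails on some interval. Among its bounded open subintervals choose one, $J$, for which $S=\operatorname{span}f''(J)$ has minimal dimension. Then $\dim S\ge2$, and every subinterval of $J$ gives the same span. Fix $c\in J$. After the change of variables $x\mapsto x-tf'(c)$ we have $f(J)-f(c)\subset S$. We look for solutions that are independent of the directions orthogonal to $S$, so we may assume that $S=\R^d$. Then \eqref{nd} holds.

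Take $T=1$ and $\theta(t)=\theta_0t(1-t)$ with $\theta_0$ small. Let $V(t)$ be the mean of $F$ over $[c-\theta(t),c+\theta(t)]$. It lies in $K(c-\theta,c+\theta)$, since otherwise a supporting hyperplane would contain the arc. Its time component is $c$, so $(V,c-\theta,c+\theta)$ is a subsolution. It remains one after adding to $V$ a sufficiently small continuous field $(0,m(t))$ supported in $[1/3,2/3]$. Proposition \ref{prop:sub} thus gives solutions with $|u-c|\le\theta(t)$ and infinitely many different values of $\int F(u)$. Extend them by $c$ for $t\notin(0,1)$. Then $F(u)$ is continuous across $t=0$ and $t=1$, so the extensions are weak solutions. This proves the last statement of the theorem, and shows that (ii) implies (iii).

Finally, assume (iii) and let $u$ be a continuous weak solution. For $v\in\R$ put
\[
m_v=\dv\big[(F(u)-F(v))\mathbf 1_{\{u>v\}}\big].
\]
This distribution is supported in $\{u=v\}$ and depends continuously on $v$. For a dense set of $v$ there is an open interval $I\ni v$ on which $f$ is the sum of an affine function and $g\,e$, where $e\in\R^d$ and either $g\equiv0$ or $g''>0$. After a Galilean change of variables, the equation on $u^{-1}(I)$ is $\pa_tu+\pa_eg(u)=0$. If $g\equiv0$, then clearly $m_v=0$.

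If $g''>0$, we are in the one-dimensional situation of \cite{Daf}, because by continuity the equation holds on every plane spanned by the time axis and $e$. On such a plane, Peano's theorem gives a characteristic through each point, defined for a locally uniform time in both directions. Lemma \ref{lem:chord} with $R=G=0$ shows that it is straight and that $u$ is constant on it. Characteristics with different slopes therefore cannot meet. Hence $g'(u)$, and so $u$, is locally Lipschitz on the plane, and the chain rule and Fubini's theorem give $m_v=0$.

By density, $m_v=0$ for all $v$. Integration against $\eta''(v)$ yields \eqref{entropy}, so (iii) implies (i).
\end{proof}

\begin{remark}
Constant data play no special role. Let $d\ge2$, assume \eqref{nd}, and let $u_0\in C^1(\T^d;J)$. Write $F_\theta(v)=(v,f_\theta(v))$ for the mean of $F$ over $[v-\theta,v+\theta]$. The field
\[
V=\Big(u_0-\int_0^t\dv_xf_{\theta(t')}(u_0)\,dt',\ f_{\theta(t)}(u_0)\Big)=F_{\theta(t)}(u_0)+O(t)
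\]
is divergence free. If $\theta(t)$ tends to zero slowly enough as $t\to0$, then $(V,u_0-\theta,u_0+\theta)$ is a subsolution on a short time interval. As above, $u_0$ is then the datum of infinitely many continuous weak solutions on that interval. For \eqref{burgers2} this applies to every periodic $C^1$ datum.
\end{remark}

\section{An example showing that the exponent is optimal}\label{sec:sharp}

We now prove Theorem \ref{thm:sharp}. The flux will carry ripples of wavelength $\de_n$ and height slightly less than $\de_n^3$. An error of that size in the direction of the $n$-th ripple can be removed by an oscillation of $u$ of amplitude $\de_n$. We arrange that the main new error points in the direction of the next ripple. The phases are localised in the state variable, as in \cite{DS}. The error is moved into a prescribed direction by repeated integration by parts, a device also used in \cite{CHI}.

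\subsection{The oscillation profile}

In this section $\T=\R/2\pi\Z$, and $\av{\cdot}$ is the mean over the periodic variables. Let
\[
X=\{\chi=(\chi_1,\chi_2,\chi_3)\in[0,1]^3:\ |\chi|^2=2,\ \max_i\chi_i=1\}.
\]

\begin{lemma}\label{lem:profile}
Let $N\ge3$. There are $\sigma>0$ and a real analytic function $A(\chi,r,s)$, defined for $\chi$ near $X$, $r=(r_1,r_2,r_3,r_*)$ near $0\in\R^3\times\mathbb C$ and $s\in\T^3$, such that
\begin{equation}\label{moments}
\av{A^k}=m_k+r_k\quad(1\le k\le N),\qquad\av{e^{\mathrm iA}}=r_* .
\end{equation}
Here $r_k=0$ for $k>3$, and the $m_k$ are the moments of the centred Gaussian of variance $2\sigma^2$. Moreover, $A$ does not depend on $s_i$ when $\chi_i=0$.
\end{lemma}

\begin{proof}
Let $h(a)=(a,\dots,a^N,\cos a,\sin a)$, let $\Gamma$ be a standard Gaussian variable, and put $\mu=(\mathbb E\,\sigma\Gamma,\dots,\mathbb E(\sigma\Gamma)^N,0,0)$. We claim that, for large $\sigma$, the point $\mu$ is interior to the convex hull of $h(\R)$.

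Otherwise there is a nonzero function $P(a)+c_1\cos a+c_2\sin a\ge0$, where $P$ is a polynomial of degree at most $N$ and $\mathbb EP(\sigma\Gamma)=0$. Then $Q(a)=\frac12(P(a+\frac\pi2)+P(a-\frac\pi2))$ is nonnegative. In the norm $\|P\|=\mathbb E|P(\sigma\Gamma)|$, scaling gives $\|Q-P\|\le C_N\sigma^{-1}\|P\|$ for $\sigma\ge1$. Also $\|Q\|=\mathbb E(Q-P)(\sigma\Gamma)\le\|Q-P\|$. Hence $\|P\|\le2C_N\sigma^{-1}\|P\|$. For large $\sigma$ this forces $P=0$ and then $c_1=c_2=0$, a contradiction.

Consequently, for $\mu'$ in a closed ball about $\mu$, there are uniformly bounded step functions $S_{\mu'}$ on $\T$, depending continuously on $\mu'$ in $L^1$, with $\av{h(S_{\mu'})}=\mu'$. Replacing them by Fej\'er means of high order changes these averages by a uniformly small amount. By Brouwer's theorem there is a trigonometric polynomial $A_0$ with $\av{h(A_0)}=\mu$.

Put $B=\sum_i\chi_iA_0(s_i)$. For $\chi\in X$, independence of the three summands gives $\av{B^k}=m_k$ for $k\le N$. It also gives $\av{e^{\mathrm iB}}=0$, since one of the $\chi_i$ equals $1$. We look for $A$ in the form $B+y\cdot h'(B)$ with $y\in\R^{N+2}$. The derivative of $\av{h(A)}$ in $y$ at $y=0$ is the Gram matrix $\av{h'(B)\otimes h'(B)}$. It is positive definite, because $B$ is continuous and nonconstant and the components of $h'$ are linearly independent on every interval. Since $X$ is compact, the analytic implicit function theorem provides the required $y(\chi,r)$.
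\end{proof}

We call a function \emph{Gevrey} if its derivatives of order $k$ are bounded by $C^{k+1}(k!)^2$. Such functions include cut-off functions. We fix a $3$-periodic Gevrey map $\chi:\R\to X$ such that $\chi_i$ vanishes near $i+3\Z$. For instance, on $[i,i+1]$ take $(\chi_i,\chi_{i+1},\chi_{i+2})=(\sin\vartheta,\cos\vartheta,1)$, with indices modulo $3$, where $\vartheta$ increases from $0$ to $\pi/2$ and is constant near the endpoints.

\subsection{The flux and the iteration}

Fix $c\in\R$ and $0<\e\le1/20$. Set
\[
b=1+\e,\qquad\gamma=\e^2,\qquad p=4+4\e b,\qquad N=\lceil6/\e\rceil,\qquad\de_n=\de_0^{\,b^n},\qquad Y_n=\de_n^{\,p},
\]
and take $\sigma$ and $A$ from Lemma \ref{lem:profile}. Constants may depend on $\e$ and $c$, but not on $n$ or on $\de_0$, which will be small. In particular we assume $\sum\de_n^\gamma\le1/4$. The choice of the exponents gives
\begin{equation}\label{exps}
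\frac{Y_{n+1}}{Y_n}=\frac{\de_{n+1}^{4+4\gamma}}{\de_n^4},\qquad
\frac{\de_n^4}{\de_{n-4}}\le\de_{n+1}^{3+3\gamma},\qquad
\de_n^5\le\de_{n+5}^{3+3\gamma},\qquad
\Big(\frac{\de_n}{\de_{n-1}}\Big)^N\le\de_n^5 .
\end{equation}
For the second relation, use $b^{-4}\le1-4\e+10\e^2$.

Let $e_1,\dots,e_8$ be the standard basis of $\R^8$, with $e_1$ the time direction. Let $j(m)=4+(m\bmod5)$ and $\tau_n=\sigma^2\sum_{m\ge n}\de_m^2$. Define
\begin{align*}
F(v)&=ve_1+v^2e_2+v^3e_3+\sum_{m\ge0}\de_m^{3+\gamma}\sin(v/\de_m)\,e_{j(m)},\\
F_n(v)&=ve_1+(v^2+2\tau_n)e_2+(v^3+6\tau_nv)e_3+\sum_{m<n}\de_m^{3+\gamma}e^{-\tau_n/\de_m^2}\sin(v/\de_m)\,e_{j(m)} .
\end{align*}
Then $F\in C^3$. Since $\tau_n\le C\de_n^2$, termwise differentiation gives
\begin{equation}\label{Fn}
|F'''|\le C,\quad|F'-F_n'|\le C\de_n^2,\quad|F''-F_n''|\le C\de_n,\quad|\pa_v^kF_{n+1}|\le C\de_n^{3-k}\ \ (k\ge3).
\end{equation}

We measure derivatives with the anisotropic convex bodies
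\[
B_n(v)=Y_n\big\{a_1\de_n^{-2}F'(v)+a_2\de_n^{-1}F''(v)+\zeta:\ |a_1|,|a_2|,|\zeta|\le1\big\}\subset\R^8 .
\]
By Taylor's formula, $B_n(v')\subset CB_n(v)$ when $|v'-v|\le C\de_n$. Given a function $u_n$ on $\R^8$, set
\[
\|\phi\|_n=\sup\Big\{\frac{|D^k\phi(z)[\xi_1,\dots,\xi_k]|}{(k!)^2}:\ z\in\R^8,\ k\ge0,\ \xi_i\in B_n(u_n(z))\Big\},
\]
and let $[\phi]_n$ be the same supremum over $k\ge1$. We say that smooth $u_n:\R^8\to\R$ and $R_n:\R^8\to\R^8$ satisfy $(H_n)$ if $V_n=F_n(u_n)+R_n$ is divergence free and
\begin{gather*}
|u_n-c|\le\sum_{m<n}\de_m^{1/2},\qquad[u_n]_n\le\de_n,\qquad\|R_n^i\|_n\le\de_n^5\quad(i=1,2,3),\\
\|R_n^{j(m)}\|_n\le(5+n-m)\,\de_m^{3+2\gamma}\quad(n\le m\le n+4).
\end{gather*}
Here superscripts denote components.

\begin{proposition}\label{prop:step}
Let $\de_0$ be small. From a pair satisfying $(H_n)$ one can construct a pair satisfying $(H_{n+1})$ such that $|u_{n+1}-u_n|\le C\de_n$ and $V_{n+1}-V_n$ is a finite sum of first derivatives of bounded fields. On any open set, the new pair depends only on the restriction of the old pair to that set.
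\end{proposition}

\begin{proof}
\emph{Step 1: rules of calculation.} For $G$ defined on $\R^8\times\T^3$, write $G=\cO(a)$ if
\begin{equation}\label{gev}
|D^kG(z,s)[w_1,\dots,w_k]|\le a\,C^{k+1}(k!)^2\qquad\text{for }k\ge0,\ w_i\in B_n(u_n(z))\times[-1,1]^3 .
\end{equation}
The following rules hold at each fixed $z$, uniformly in $s$. We may therefore freeze any auxiliary vector or constant at the point $z$ under consideration.

(a) $\cO(a)\cO(a')=\cO(aa')$, by Leibniz's rule.

(b) A Gevrey function of arguments that satisfy \eqref{gev} with $a=1$ for $k\ge1$ is $\cO(1)$. This follows from Fa\`a di Bruno's formula. Indeed, for a partition of $\{1,\dots,k\}$ into $l$ blocks of sizes $k_i$, the number $l!\prod k_i!$ is at most $k!$, and its sum over all partitions is $2^{k-1}k!$.

(c) The class $\cO(a)$ is preserved by taking the mean in $s$. It is also preserved by a bounded number of derivatives along frozen vectors of $B_n(u_n(z))\times[-1,1]^3$, since $(k+l)!\le2^{k+l}k!\,l!$. In particular, a coordinate derivative in $z$ costs a factor $Y_n^{-1}$.

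(d) Let $\omega=(1,2^{1/3},4^{1/3})$ and $\mathcal D=\omega\cdot\nabla_s$. Liouville's inequality gives $|\omega\cdot k|\ge C^{-1}|k|^{-2}$ for $k\in\Z^3\setminus\{0\}$. Thus $\mathcal D^{-1}$ is bounded from $C^6(\T^3)$ to $C^0(\T^3)$ on functions of mean zero. By (c), it preserves $\cO(a)$ on such functions.

\emph{Step 2: the mean flux.} Put
\[
U(z,s)=u_n+\de_nA\big(\chi(u_n/\de_n),r(z),s\big),\qquad M=V_n-\av{F_{n+1}(U)},
\]
where $r$ is chosen as follows. For $i=1,2,3$, the relations \eqref{moments} and $\tau_n=\tau_{n+1}+\sigma^2\de_n^2$ give
\[
M^i=R_n^i-\sum_{l=1}^i\frac{\pa_v^lF^i_{n+1}(u_n)}{l!}\,\de_n^lr_l .
\]
This system is triangular with unit diagonal. We solve $M^1=M^2=M^3=0$ and get $\de_n^lr_l=\cO(\de_n^5)$. We also take
\[
r_*=\mathrm i\,e^{-\mathrm iu_n/\de_n}\,e^{\tau_{n+1}/\de_n^2}\,\de_n^{-3-\gamma}R_n^{j(n)}=\cO(\de_n^\gamma).
\]
Thus $r$ stays in a small neighbourhood of $0$, and $U-u_n=\cO(\de_n)$ by (b). By the choice of $r_*$, the ripple $m=n$ contributes exactly $R_n^{j(n)}e_{j(n)}$ to $\av{F_{n+1}(U)}$.

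For $m<n$ put $q=\de_n/\de_m$. The $m$-th ripple contributes to $\av{F_{n+1}(U)}-F_n(u_n)$ the vector
\[
\de_m^{3+\gamma}e^{-\tau_{n+1}/\de_m^2}\operatorname{Im}\Big[e^{\mathrm iu_n/\de_m}\big(\av{e^{\mathrm iqA}}-e^{-\sigma^2q^2}\big)\Big]e_{j(m)} .
\]
By \eqref{moments} and Taylor's formula,
\[
\av{e^{\mathrm iqA}}-e^{-\sigma^2q^2}=\sum_{l=1}^3\frac{(\mathrm iq)^lr_l}{l!}+\cO(q^{N+1}).
\]
By \eqref{exps}, the contribution is therefore $\cO(\de_m^\gamma\de_n^5)$. Summing over $m$, we find
\begin{equation}\label{M}
M^1=M^2=M^3=0,\qquad M^{j(n)}=\cO(\de_n^5),\qquad M^i=R_n^i+\cO(\de_n^5)\ \text{ for all other }i .
\end{equation}

\emph{Step 3: the oscillating flux.} Let $W=F_{n+1}(U)-\av{F_{n+1}(U)}$. Freeze $v=u_n(z)$ at a given point and expand $F_{n+1}$ about $v$. By \eqref{Fn} and (b),
\[
W=\de_nF'(v)W_1+\de_n^2F''(v)W_2+\de_n^3W_3,
\]
where the scalars $W_1,W_2$ and the vector $W_3$ are $\cO(1)$ at that point. The vectors $\de_nF'(v)$, $\de_n^2F''(v)$ and $\de_n^3e_i$ all belong to $\de_n^3Y_n^{-1}B_n(v)$. Hence
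\begin{equation}\label{W}
W=\cO(\de_n),\qquad\dv_zW=\cO(\de_n^3/Y_n).
\end{equation}

Let $j=j(n+1)$. For $i=1,2,3$, let $v_i(z)$ be the largest point of $\de_n(i+3\Z)$ not exceeding $u_n(z)$. Choose $\nu_i\in e_j+\operatorname{span}\{e_1,e_2,e_3\}$ so that the first three derivatives of $h_i=\nu_i\cdot F_{n+1}$ vanish at $v_i$. Then $|\nu_i|\le C$. The component $F_{n+1}^j$ contains only ripples with $m\le n-4$. So $|\pa_v^kh_i|\le\de_{n-4}^{3-k}$ for $k\ge4$, and $h_i=0$ if $n<4$. Taylor's formula and \eqref{exps} give
\begin{equation}\label{h}
\de_n^k|\pa_v^kh_i(v)|\le C\de_{n+1}^{3+3\gamma}\qquad\text{for }k\ge1,\ |v-v_i|\le C\de_n .
\end{equation}
With $\nu_i$ frozen, it follows that
\begin{equation}\label{nuW}
\nu_i\cdot W=h_i(U)-\av{h_i(U)}=\cO(\de_{n+1}^{3+3\gamma}).
\end{equation}

\emph{Step 4: the new pair.} Put
\[
\lambda=\frac{\de_n^3}{Y_n\,\de_{n+1}^{3+3\gamma}},\qquad\Phi_i(z)=\lambda\omega_i\,\nu_i\cdot z,\qquad G^\sharp(z)=G(z,\Phi(z)).
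\]
The vector $\nu_i$ is locally constant, except where $u_n/\de_n\in i+3\Z$. Near such points $\chi_i=0$, so all the functions used below are independent of $s_i$. Their compositions with $\Phi$ are therefore smooth, and we may differentiate them as if $\Phi$ were linear. Define
\[
Z=\sum_{l=0}^{N-1}(-1)^l(\lambda\mathcal D)^{-l-1}\pa_{z_j}^lW,\qquad E=(-1)^N(\lambda\mathcal D)^{-N}\pa_{z_j}^NW .
\]
Since $\nu_i\cdot e_j=1$, we have $\pa_{z_j}(Z^\sharp)=((\lambda\mathcal D+\pa_{z_j})Z)^\sharp=W^\sharp-E^\sharp$. Set
\[
u_{n+1}=U^\sharp,\qquad V_{n+1}=V_n+\pa_{z_j}(Z^\sharp)-e_j\dv(Z^\sharp).
\]
Then $V_{n+1}$ is divergence free, $Z^\sharp$ is bounded, $|u_{n+1}-u_n|\le C\de_n\le\de_n^{1/2}$, and the construction is local. The new error is
\begin{equation}\label{R}
R_{n+1}=M-E^\sharp-e_j\Big(\dv_zZ+\lambda\sum_i\omega_i\,\pa_{s_i}(\nu_i\cdot Z)\Big)^\sharp .
\end{equation}
Note that $\lambda Y_n\ge\de_n^{-3\e}$. By (c), (d), \eqref{W} and \eqref{nuW},
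\begin{equation}\label{errors}
E=\cO(\de_{n+1}^6),\qquad\dv_zZ+\lambda\sum_i\omega_i\,\pa_{s_i}(\nu_i\cdot Z)=\cO(\de_{n+1}^{3+3\gamma}).
\end{equation}

\emph{Step 5: the new estimates.} Let $\theta=\lambda Y_{n+1}=\de_{n+1}^{1+\gamma}/\de_n$. By \eqref{exps},
\[
B_{n+1}(u_{n+1})\subset C\,\frac{Y_{n+1}}{Y_n}\,\frac{\de_n^2}{\de_{n+1}^2}\,B_n(u_n)\subset C\theta B_n(u_n).
\]
By \eqref{Fn} and \eqref{h}, we have $|\nu_i\cdot F'(u_{n+1})|\le C\de_{n+1}^2$ and $|\nu_i\cdot F''(u_{n+1})|\le C\de_{n+1}$. Hence $|D\Phi[\xi]|\le C\theta$ for $\xi\in B_{n+1}(u_{n+1})$. If $G$ satisfies \eqref{gev} at order $k$, then
\[
|D^kG^\sharp[\xi_1,\dots,\xi_k]|\le Ca\,(C\theta)^k(k!)^2\qquad\text{for }\xi_i\in B_{n+1}(u_{n+1}).
\]
For small $\de_0$ we have $C\theta\le1$. Applying this to $G=U$ with $k\ge1$, we get $[u_{n+1}]_{n+1}\le C\theta\de_n\le\de_{n+1}$. We also see that $G=\cO(a)$ implies $\|G^\sharp\|_{n+1}\le Ca$, and that $\|\cdot\|_{n+1}\le\|\cdot\|_n$.

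Now combine \eqref{M}, \eqref{R} and \eqref{errors}. For $i\le3$ we obtain $\|R_{n+1}^i\|_{n+1}\le C\de_{n+1}^6\le\de_{n+1}^5$. For $n+1\le m\le n+5$, by \eqref{exps}, the new terms in the component $j(m)$ have norm at most $C\de_m^{3+3\gamma}\le\de_m^{3+2\gamma}$. They are added to $R_n^{j(m)}$ if $m\le n+4$, and they replace it if $m=n+5$. This proves $(H_{n+1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Start from $u_0=c$ and $R_0=\de_0^{3+2\gamma}\rho(t)e_4$. We make two choices of $\rho$. The first is $\rho=0$. The second is a Gevrey function with values in $[0,1]$ that vanishes for $t\le0$ and equals $1$ for large $t$, dilated so that $\|\rho\|_0\le1$. Both pairs satisfy $(H_0)$, and we iterate Proposition \ref{prop:step}.

We have $|u_{n+1}-u_n|\le C\de_n$ and $|\nabla u_n|\le\de_n/Y_n=\de_n^{1-p}$. By interpolation,
\[
\|u_{n+1}-u_n\|_{C^\alpha}\le C\de_n^{\,1-\alpha(1+b(p-1))}.
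\]
So $u_n$ converges in $C^\alpha(\R^8)$ for every $\alpha<\alpha_\e:=1/(1+b(p-1))$, and the limit satisfies $|u-c|\le1/4$. Since $V_n\to F(u)$ uniformly, $u$ is a weak solution.

By locality, the two solutions coincide for $t\le0$. The mean of $V_n-V_0$ over the cube $[0,\ell]^8$ tends to zero as $\ell\to\infty$, for each $n$. By uniform convergence, the same is true of $F(u)-V_0$. The two fields $V_0$ have different limiting means, so the two solutions are distinct.

Finally, for each integer $k\ge20$ carry out this construction with $c=k$ and $\e=1/k$. Choose $f\in C^3(\R;\R^7)$ that agrees with the $k$-th flux on $[k-1/4,k+1/4]$ for every $k$. Since $\alpha_\e\to1/4$ as $\e\to0$, this flux has the required property.
\end{proof}

\end{document}
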